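\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Kh}{Kh}
\DeclareMathOperator{\HH}{HH}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bU}{\mathbb U}
\newcommand{\bA}{\mathbb A}
\newcommand{\bH}{\mathbb H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\sB}{\mathsf B}
\newcommand{\m}{\mathbf m}

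\begin{document}

\title{Khovanov homology from Heegaard splittings of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each even integer $k\geq 4$ we construct a finite-dimensional homology $\cK_k(Y,L)$ for links $L$ in arbitrary closed oriented 3-manifolds $Y$. It is defined from a Heegaard splitting, its dimension does not depend on the splitting, and it has an unoriented skein exact triangle. For a link in $S^3$ of bridge number at most $k/2$ it is Khovanov homology, with complex coefficients and with the gradings forgotten. The construction uses matrix factorizations over a Hecke algebra attached to the Heegaard surface. We compute the invariant for local links in all lens spaces when $k$ is large.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Khovanov homology \cite{Khovanov} is defined from planar diagrams, and this ties it to links in $S^3$. Seidel and Smith \cite{SS} proposed to obtain it from a splitting of $S^3$ along a sphere, as the Floer homology of two Lagrangians in a nilpotent slice. Abouzaid and Smith \cite{AS} confirmed this in characteristic zero. One would like to replace the sphere by a Heegaard surface of any genus, and so reach every closed 3-manifold. Boozer \cite{Boozer} took up this problem for lens spaces and proposed moduli spaces of Hecke modifications as replacements for the slice. The steps he left open include a mapping class group action, objects for the two handlebodies, independence of the splitting, and agreement with Khovanov homology in $S^3$.

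Extensions of Khovanov homology are known for interval bundles over surfaces \cite{APS}, for $\mathbb{RP}^3$ \cite{Gabrovsek}, for $S^1\times S^2$ \cite{Rozansky}, and for connected sums of such manifolds \cite{Du,Willis}. Skein lasagna modules \cite{MWW} apply to any 3-manifold, but they depend on a 4-manifold that it bounds and need not be finite-dimensional. Colin, Honda and Tian \cite{CHT} define an invariant of transverse links in fibered 3-manifolds. We know of no earlier construction that starts from a Heegaard splitting of an arbitrary pair $(Y,L)$, is independent of the splitting, and recovers Khovanov homology. We give one here. It depends on an even integer $k\geq4$, which is fixed throughout.

\begin{theorem}\label{thm:invariance}
Let $L$ be a link, possibly empty, in a closed connected oriented 3-manifold $Y$. Definition \ref{def:K} assigns to each Heegaard diagram of $(Y,L)$ a finite-dimensional vector space $\cK_k(Y,L)$ over a field of rational functions over $\C$. Its dimension depends only on $(Y,L)$ and $k$.
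\end{theorem}

\begin{theorem}\label{thm:kh}
If $L\subset S^3$ has bridge number $n$ and $k\geq 2n$, then
\[
\dim\cK_k(S^3,L)=\dim\Kh(L;\C).
\]
\end{theorem}

The bound in Theorem \ref{thm:kh} involves neither the number of crossings nor the splitting used. So one invariant of links in all 3-manifolds agrees with Khovanov homology on all links of bridge number at most $k/2$, and every link in $S^3$ is reached as $k$ grows.

\begin{theorem}\label{thm:properties}
The invariant has the following properties.
\begin{enumerate}
\item If $L_0$ and $L_1$ are the two resolutions of a crossing of $L\subset Y$, then for suitable diagrams there is an exact triangle relating $\cK_k(Y,L)$, $\cK_k(Y,L_0)$ and $\cK_k(Y,L_1)$.
\item $\dim\cK_k(Y\#Y',L\sqcup L')=\dim\cK_k(Y,L)\cdot\dim\cK_k(Y',L')$.
\item $\dim\cK_k(L(p,q),\varnothing)=p^k$ for every lens space $L(p,q)$.
\end{enumerate}
\end{theorem}

In outline, the construction is as follows. We deform the $d$-th symmetric power of the Fukaya category of the Heegaard surface by a parameter $\hbar$. The result is an explicit algebra, in which the particles on each arc carry a degenerate affine Hecke algebra with polynomial generators $x_i$. A rigidity theorem shows that its derived category depends only on the surface. We then pass to matrix factorizations of
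\[
W=x_1^{k+1}+\cdots+x_d^{k+1}.
\]
A handlebody defines an object with $k$ particles on each meridian curve and one particle on each arc of the link. The function $W$ has no critical point on $\mathrm{Sym}^{k+1}\C$, so $k+1$ particles cannot share an arc. This gives invariance under handle slides. On a sphere with $2n$ marked points, $W$ acts by zero on the relevant modules once $k\geq2n$, and Khovanov homology remains.

Several ingredients come from earlier work. In genus zero our algebra is a form of Webster's tensor product algebra \cite{Webster,Webster-2}, whose Floer-theoretic meaning is explained in \cite{ADLSZ}. The presentation by chords follows bordered Floer homology \cite{LOT,MR}. The deformation is a surface version of that of Gan and Ginzburg \cite{GG}, and related surface categories are proposed in \cite{CHT}. Van de Kreeke has studied local models built from nil-Hecke algebras \cite{vdK} and has used uniqueness of deformations for Coulomb branches \cite{vdK-2}. The potential is that of Khovanov and Rozansky \cite{KR}. A curve with $k$ particles plays the part of the integral in Kuperberg's invariant \cite{Kuperberg}.

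The results have limits. The construction is algebraic, and we prove nothing about Floer homology in the spaces of \cite{Boozer}. We do not extend the bigrading, and we do not prove that the invariance isomorphisms are canonical. By Theorem \ref{thm:properties}(3), the dimensions need not stabilize in $k$ when $Y\neq S^3$.

Section \ref{sec:terminology} fixes terminology. Section \ref{sec:algebras} defines the algebras and proves the rigidity theorem. Section \ref{sec:branes} constructs the objects attached to handlebodies. Section \ref{sec:invariant} proves invariance and treats lens spaces, and Section \ref{sec:sphere} makes the comparison with Khovanov homology. Section \ref{sec:directions} mentions open problems. Background on Fukaya categories of surfaces and on matrix factorizations is in Appendices \ref{app:fukaya} and \ref{app:mf}.

\section{Terminology}\label{sec:terminology}

\begin{definition}
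A \emph{marked surface} is a compact oriented surface $S$ with a framing of its tangent bundle, a finite set $P$ of interior \emph{marked points}, and a finite set of \emph{stops} on $\partial S$. Each boundary circle has at least one stop, and each component has at least two. An \emph{arc} is a properly embedded oriented arc that misses the stops and $P$. It has a left and a right \emph{side}. A \emph{stop arc} cuts off a small disc around one stop.
\end{definition}

\begin{definition}
A \emph{system} $\Gamma$ is a set of disjoint arcs that cuts $S$ into discs, called \emph{faces}. Each face either has one stop and no marked point, or is a \emph{bigon}, with two arc sides, one marked point and no stop. The two arcs of a bigon are oriented in parallel. A \emph{chord} is a segment of $\partial S$ between consecutive arc ends that contains no stop, with the boundary orientation.
\end{definition}

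A chord runs from a side of one arc to a side of a different arc. We write $\rho$ for the chord of a bigon that starts at a right side, and $\bar\rho$ for the other one. A nonempty set of disjoint arcs on a connected marked surface extends to a system if each complementary component contains a stop. Indeed, in each component one can enclose the marked points in bigons along one of the arcs and then cut up the rest. We allow a \emph{cut} of $S$ along any single arc with this property, and we put a new stop on each copy of the arc.

\begin{example}
The \emph{strip} $S(n)$ is a disc with two stops and $n$ marked points. It has a system of parallel arcs $e_0,\dots,e_n$, where $e_0$ and $e_n$ are the stop arcs.
\end{example}

\begin{definition}
A \emph{matching arc} is an embedded path in the interior of $S$ that meets $P$ exactly in its two ends. There are two \emph{elementary pieces}: the strip $S(2)$ with its matching arc, and the annulus with two stops, no marked point, and its core curve. A \emph{multicurve} $\gamma\subset S$ is a disjoint union of closed curves and matching arcs such that successive cuts, disjoint from $\gamma$, divide $S$ into elementary pieces and surfaces that miss $\gamma$.
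\end{definition}

The closed curves of a multicurve are independent in $H_1(S)$.

\begin{lemma}\label{lem:cuts}
Let $\Sigma$ be connected, with one boundary circle and two stops. Let $N_1,\dots,N_r$ be disjoint connected subsurfaces of its interior that contain $P$ and have connected planar complement. Make each $N_i$ a marked surface with one stop on each boundary circle, except that one circle may have two. Then successive cuts of $\Sigma$ split off the $N_i$.
\end{lemma}

\begin{proof}
Draw a path between the stops of $\Sigma$ that passes through each $N_i$ having a circle with two stops, entering at one of these and leaving at the other. Join each remaining stop to the path by an edge. We may identify $\Sigma$ with a thickening of the union of the $N_i$, the path and the edges. Cut across the edges, and then across the path, at the stops of the $N_i$. Each cut leaves an existing stop in every component.
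\end{proof}

\begin{definition}
Put $L$ in $n$-bridge position with respect to a genus $g$ Heegaard surface of $Y$. Delete a disc from the surface and add two stops, to obtain $\Sigma$ with $P=\Sigma\cap L$. In each handlebody choose $g$ meridian discs that cut it to a ball and $n$ bridge discs, all disjoint. They meet $\Sigma$ in $g$ closed curves and $n$ matching arcs, which form a multicurve by Lemma \ref{lem:cuts}. If $\alpha$ and $\beta$ are the two multicurves, we call $(\Sigma,\alpha,\beta)$ a \emph{Heegaard diagram} of $(Y,L)$.
\end{definition}

A \emph{slide} of a component $\delta$ of a multicurve over another component $\eta$ replaces $\delta$ by its band sum with a boundary circle of a thin neighborhood of $\eta$. The band avoids the multicurve.

\section{Hecke algebras of marked surfaces}\label{sec:algebras}

\subsection{One particle}

Let $\cD(S)$ be the partially wrapped Fukaya category of $S$ over $\C[w]$, in which a polygon that covers $P$ a total of $j$ times is counted with the factor $w^j$. For a system $\Gamma$, let $A=A(\Gamma)$ be the $\C[w]$-linear path algebra of the chords, with one relation for each pair of consecutive chords $\tau,\tau'$ of a face. The relation is $\tau'\tau=0$ if the face has a stop, and $\tau'\tau=w$ if it is a bigon. The following standard facts are reviewed in Appendix \ref{app:fukaya}.

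\begin{lemma}\label{lem:fukaya}
\begin{enumerate}
\item A system $\Gamma$ generates $\cD(S)$, with endomorphism algebra $A(\Gamma)$. This algebra is free of finite rank over $\C[w]$ and has finite global dimension.
\item A closed component of a multicurve, with the universal local system $\C[X^{\pm1}]$, defines a module with derived endomorphism algebra $\C[X^{\pm1},w]$. A matching arc defines a module with derived endomorphism algebra $\C\oplus\C[-2]$.
\item Up to shift these modules depend only on the isotopy class relative to $P$. They are orthogonal to arcs, closed curves and matching arcs that are disjoint from them. A matching arc takes a one-dimensional value on an arc that crosses it once.
\end{enumerate}
\end{lemma}

Morphisms have three gradings. The \emph{degree} comes from the framing, and a chord has even degree exactly when it joins a left side and a right side. The \emph{class} lies in $H_1(S)$, and is defined after joining each object to a base point. The \emph{weight} is an integer, with $w$ of weight 1. It is defined after joining each marked point to $\partial S$. In $A^{\otimes d}\rtimes S_d$ there is a fourth grading, the \emph{sign} of the permutation. Tensor products obey the Koszul rule for the degree.

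The arcs and chords form a graph that is homotopy equivalent to $S$, if we regard $\rho$ and $\bar\rho$ as one edge. So the source, target and class of a monomial in $A^{\otimes d}\rtimes S_d$ determine which chords it contains, up to pairs $\rho,\bar\rho$. In particular they determine its degree. After regrading by the class, we may assume that the chords $\bar\rho$ have weight 1 and the others have weight 0. We may likewise treat $A$ as a superalgebra in degree 0. A change of framing is an even regrading by the class, and does not affect the invariant.

\subsection{Several particles}

The degenerate affine Hecke algebra $H_m$ is generated over $\C[\hbar]$ by $S_m$ and commuting \emph{dots} $x_1,\dots,x_m$. The relations are $x_{i+1}s_i-s_ix_i=\hbar$, and $s_ix_j=x_js_i$ for $j\neq i,i+1$. An \emph{occupancy} $\m$ places $m_e$ particles on each arc $e\in\Gamma$. The particles on an arc are ordered from its left side to its right side. We write occupancies as monomials, such as $e^2f$, and we put $H_\m=\bigotimes_eH_{m_e}$.

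\begin{definition}
The $\C[\hbar]$-linear category $B=B_d(\Gamma)$ has as objects the occupancies with $d$ particles. It is generated by the algebras $H_\m$ and the chords. A chord removes the outermost particle at its initial side and makes it the outermost particle at its final side. The relations are as follows, whenever their terms are defined.
\begin{enumerate}
\item[(B1)] A chord commutes with all dots, which follow their particles, and with the permutations of the particles that it does not move.
\item[(B2)] Chords with no side in common supercommute.
\item[(B3)] $\tau\tau s=(-1)^{|\tau|}s\tau\tau$ for every chord $\tau$.
\item[(B4)] If $\tau'$ follows $\tau$ in a face with a stop, then $\tau'\tau=0$ and $\tau's\tau=(-1)^{|\tau||\tau'|}\tau\tau'$.
\item[(B5)] In a bigon, $\bar\rho\rho=x$, $\rho\bar\rho=y$ and $\rho s\bar\rho-\bar\rho s\rho=\hbar$. Here $x$ and $y$ are the outermost dots at the initial and final sides of $\rho$.
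\end{enumerate}
In each case $s$ is the simple transposition of the two particles that move.
\end{definition}

The ring $R_d$ of symmetric polynomials in all $d$ dots is central, by (B1). The four gradings extend to $B$, with $\hbar$ of degree 0, class 0, weight 1 and odd sign. Here the sign of a chord is that of the permutation by which it reorders the particles, for a fixed ordering of $\Gamma$.

\begin{lemma}\label{lem:pbw}
The category $B$ is flat over $\C[\hbar]$, and $B/\hbar$ is a skeleton of $A^{\otimes d}\rtimes S_d$. Hence $B$ is free of finite rank over the polynomials in $\hbar$ and the dots, and has finite global dimension.
\end{lemma}

\begin{proof}
For $\hbar=0$ the relations are those of $A$, together with the statement that operations on different particles supercommute. This identifies $B/\hbar$.

For flatness, replace the dots of $H_m$ by Drinfeld's generators
\[
w_i=x_i+\tfrac{\hbar}{2}\textstyle\sum_{j\neq i}\operatorname{sgn}(j-i)\,(i\;j),
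\]
which are permuted by $S_m$. Filter by the number of dots and chords. The quadratic parts of the relations present the wreath product of the algebra obtained from $A$ by setting $\rho\bar\rho=\bar\rho\rho=0$. That algebra is the tensor product of $\C[w]$ with a quadratic monomial algebra. So the wreath product is Koszul over the semisimple algebra of permutations. By the PBW criterion \cite{BG} (see \cite{GG} for a semisimple base), it suffices to resolve the ambiguities of length three.

Those with at most one chord resolve because $H_\m$ is flat and is free over its parabolic subalgebras. For two chords and a dot, we must move the dot across (B2)--(B5). This is immediate from (B1) unless the dot meets $s$. In (B3) an even chord preserves the order of the two particles and an odd chord reverses it, so the two error terms $\pm\hbar\tau\tau$ cancel. In (B4) the error term is $\pm\hbar\tau'\tau=0$. In (B5) the element $Z=\rho s\bar\rho-\bar\rho s\rho$ satisfies $Zx-yZ=\hbar(x-y)$, as does $\hbar$, and both commute with $x+y$.

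An ambiguity with three chords involves no deformed relation unless two of the chords are $\rho,\bar\rho$ for one bigon. If the third chord lies in another face, it commutes with each term of (B5). If all three lie in the bigon, with arcs $e$ and $f$, use the representation in $H_{m_e+m_f}$ that sends $\rho$ to 1 and $\bar\rho$ to the dot of the moving particle. It satisfies the relations and is faithful modulo $\hbar$, so no further relation can arise.
\end{proof}

\subsection{Lifts}

Modules are graded dg right modules, considered in the derived category. We write $P_\m$ for the representable module. A module is \emph{bounded} if, in each class, it has finitely many degrees and its weights are bounded below. A \emph{lift} of a $B/\hbar$-module is a bounded $B$-module together with an identification of its derived reduction. Any $d$ modules over $A$ define a $B/\hbar$-module, by tensor product and induction to $A^{\otimes d}\rtimes S_d$. We call it their \emph{product}.

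\begin{lemma}\label{lem:lifts}
\begin{enumerate}
\item A bounded module with zero reduction is zero. If $X$ is perfect, $Y$ is bounded, and $\Ext^*(X/\hbar,Y/\hbar)=0$, then $\Ext^*(X,Y)=0$.
\item If $\Ext^1(X_0,X_0)$ vanishes in class zero, then $X_0$ has at most one lift up to isomorphism. If also $X_0$ is perfect and $\Ext^2(X_0,X_0)$ vanishes in class zero, then it has a perfect lift.
\end{enumerate}
\end{lemma}

\begin{proof}
Bounded modules are $\hbar$-adically complete in the graded sense, which gives (1). For (2), lift modulo successive powers of $\hbar$. The obstructions for isomorphisms lie in $\Ext^1$, and those for objects lie in $\Ext^2$.
\end{proof}

\subsection{Change of system}

\begin{theorem}\label{thm:rigid}
For any systems $\Gamma$ and $\Gamma'$ on $S$ there is a graded $R_d[\hbar]$-linear derived Morita equivalence between $B_d(\Gamma)$ and $B_d(\Gamma')$. Its reduction is the equivalence given by Lemma \ref{lem:fukaya}(1).
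\end{theorem}

\begin{proof}
We may assume that $d\geq2$, that $S$ is connected, and that $S\neq S(0)$. Then every arc of a system meets a chord. (Reversing the only arc of $S(0)$ corresponds to $x_i\mapsto x_{d+1-i}$ and $s_i\mapsto-s_{d-i}$.)

\emph{Step 1: we may assume that $\Gamma$ and $\Gamma'$ share an arc $e$.}
Fix a stop arc $e_0$, and suppose that it is not in $\Gamma$. If $\Gamma$ has a nonseparating arc $f$, then $\{e_0,f\}$ extends to a system. Otherwise $S$ is a disc, and the faces form a tree with at least two leaves. These give stop arcs $f,f'\in\Gamma$ different from $e_0$, and again $\{e_0,f\}$ extends. So every system shares an arc with a system containing $e_0$.

\emph{Step 2: a second deformation.}
Put $A=A(\Gamma')$ and $\Lambda=A^{\otimes d}$. A product of arcs of $\Gamma'$ has class zero endomorphisms only in degree 0, so it lifts to a perfect $B_d(\Gamma)$-module. These lifts generate, since their reductions do. Let $B'$ be their derived endomorphism algebra. The degree of a morphism is determined by its ends and class, so $B'$ is formal over $R_d[\hbar]$. It is a flat graded deformation of a skeleton of $\Lambda\rtimes S_d$. We must compare it with $B_d(\Gamma')$.

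Two such deformations that agree modulo $\hbar^r$ differ in the next order by an element of
\[
\HH^2(\Lambda\rtimes S_d)=\Big(\bigoplus_{\sigma\in S_d}\HH^2(\Lambda,\Lambda\sigma)\Big)^{S_d}
\]
of class zero, weight $-r$ and sign $(-1)^r$.

\emph{Step 3: these elements span at most a line for $r=1$, and vanish for $r\geq2$.}
Let $O=\C[w_1,\dots,w_d]$, the functions on $V=\C^d$. We use the spectral sequence with terms $\HH^p_O(\Lambda,\HH^q(O,\Lambda\sigma))$. If $V^\sigma$ has codimension $l$, then
\[
\HH^q(O,\Lambda\sigma)=\Lambda\sigma|_{V^\sigma}\otimes\det(V/V^\sigma)\otimes\textstyle\bigwedge^{q-l}V^\sigma,
\]
and the last two factors together have weight $-q$. Below, a subscript on a chord indicates the particle that it moves.

Suppose $(p,q)=(2,0)$. Then $\sigma=1$, so $r$ is even. But a class zero cochain can lower the weight of a quadratic relation only by deleting a pair $\rho,\bar\rho$, which lowers it by 1.

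Suppose $(p,q)=(0,2)$. We have an element $z\in\Lambda\sigma|_{V^\sigma}$ that commutes with $\Lambda$ and has weight $2-r$. If $r=2$, then $z$ is $\sigma$ times a combination of idempotents fixed by $\sigma$. For $\sigma\neq1$, commuting $z$ with a chord on a particle moved by $\sigma$ shows that $z=0$. For $\sigma=1$ it is a scalar, and $\bigwedge^2V$ has no invariants. If $r=1$, we may take $\sigma=(1\;2)$. Since $\sigma$ acts by $-1$ on $V/V^\sigma$, we need $\sigma z\sigma=-z$. Then $z$ is a combination of elements $(\rho_1\bar\rho_2-\bar\rho_1\rho_2)\sigma$. Start with both particles on the initial arc of $\rho$. There $\rho_1z=0$, while $z\rho_1$ contains $w_1\rho_1\sigma$ with the corresponding coefficient. So $z=0$.

Suppose $(p,q)=(1,1)$. A class zero $O$-linear derivation has weight at least 0. Hence $r=1$, we may take $\sigma=(1\;2)$, and we have a derivation $D$ of weight 0 that changes sign under conjugation by $\sigma$. It follows that $D(\tau_j)=0$ for $j\geq3$, and that
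\[
D(\tau_1)=a_\tau\tau_1\sigma+b_\tau\sigma\tau_1,\qquad D(\tau_2)=-a_\tau\tau_2\sigma-b_\tau\sigma\tau_2 .
\]
Here $\sigma$ is applied only when particles 1 and 2 lie on the same arc. The coefficients do not depend on the other particles, because their chords commute with $\tau_1$. Attach $a_\tau$ to the initial end of $\tau$ and $b_\tau$ to its final end, and apply $D$ to the relations.
\begin{itemize}
\item The relation $[\tau_1,\tau_2]=0$ gives $b_\tau=\pm a_\tau$.
\item For $\tau'\neq\tau$, the relation $[\tau_1,\tau'_2]=0$ gives $a_{\tau'}=-a_\tau$ if the chords start on the same arc, and $b_{\tau'}=-b_\tau$ if they end on the same arc. It gives $a_{\tau'}=b_\tau$ if $\tau'$ starts opposite the side where $\tau$ ends.
\item If $\tau'$ starts at the side where $\tau$ ends, the relation for $\tau'_1\tau_1$ gives $a_{\tau'}=-b_\tau$.
\end{itemize}
Since $S$ is connected, one coefficient determines all the others.

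\emph{Step 4: conclusion.}
For the deformation $B_d(\Gamma')$, the derivation $D$ is $\hbar^{-1}[w_1-w_2,\,\cdot\,]$. Its coefficients are $\pm1$ by (B1). So Step 3 gives an isomorphism, equal to the identity modulo $\hbar$, from $B'$ to $B_d(\Gamma')$ with $\hbar$ replaced by $c\hbar$. The first-order classes are pulled back from two particles, so the scalar $c$ does not depend on $d$.

Restrict this isomorphism to the class zero endomorphisms of $e^d$, which form a degenerate affine Hecke algebra on both sides. By weight and sign, it maps $w_i$ to $w_i+\hbar z_i$ with $z_i\in\C S_d$ odd. Drinfeld's relations have no term linear in $\hbar$, so the $z_i$ define an odd derivation of $O\rtimes S_d$ of weight $-1$. The odd part of $\HH^1(O\rtimes S_d)$ is zero, because a transposition acts by $-1$ on $V/V^\sigma$. There are no inner derivations of negative weight, so $z_i=0$. For $d\geq3$ the commutator $[w_1,w_2]$ is $\hbar^2$ times a nonzero element of $\C S_d$. Hence $c^2=1$.

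If $c=-1$, multiply each morphism by its sign. This does not change the induced functor on graded modules modulo $\hbar$, so we may take $c=1$. The two maps from $R_d[\hbar]$ to the center agree on $e^d$. The class zero center of $\Lambda\rtimes S_d$ is $R_d$, so a central element of class zero is determined by its value on $e^d$. Hence the two maps agree.
\end{proof}

We therefore write $B_d(S)$. A diffeomorphism of marked surfaces induces an equivalence that carries lifts of products of curves to lifts of the products of their images.

\subsection{Cutting}

Cut $S$ along an arc $e$, and choose a system that contains $e$. On the cut surface it gives a system in which $e$ has become two stop arcs. Placing the particles of these two arcs side by side on $e$ defines an $R_d[\hbar]$-linear functor
\[
B_d(S^{\mathrm{cut}})\longrightarrow B_d(S).
\]
We write $\Ind$ and $\Res$ for extension and restriction of scalars. They preserve perfect and bounded modules, by Lemma \ref{lem:pbw}. Modulo $\hbar$, the functor $\Ind$ sends a product of curves to the product of the same curves in $S$. On a disconnected surface we write $\boxtimes$ for the external tensor product.

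\section{Branes}\label{sec:branes}

Let $\sB$ be obtained from $B_d(S)$ by setting $\hbar=1$ and localizing $R_d$ at the origin. It keeps the gradings by degree and class. Let $\cC(S)$ be its category of matrix factorizations of $W=\sum x_i^{k+1}$, for the number of particles under discussion. We use the facts (M1)--(M3) and the term \emph{$W$-module} from Appendix \ref{app:mf}. The equivalences and functors of Section \ref{sec:algebras} act on these categories.

In the polynomial representation of $H_m$ we have
\begin{equation}\label{eq:demazure}
s_i=1+(\hbar+x_i-x_{i+1})\,\partial_i,
\end{equation}
where $\partial_i$ is the Demazure operator with $\partial_i(x_{i+1})=1$. So our localization turns $H_m$ into the localized nil-Hecke algebra, which is a matrix algebra over the localization of $R_m$.

\subsection{Elementary pieces}

Let $\varepsilon_1,\dots,\varepsilon_k\in R_k$ be the elementary symmetric polynomials. Since $k$ is even, Newton's identities give $W=\sum_{i\leq k/2}\varepsilon_if_i$ in $R_k$, where $f_i$ is $\pm(k+1)\varepsilon_{k+1-i}$ plus decomposable terms. So $W$ is a split quadratic form in the coordinates $\varepsilon_i,f_i$. The factorization
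\[
K=R_k/(\varepsilon_1,\dots,\varepsilon_{k/2})
\]
has endomorphism algebra $\C$, and is a summand of the factorization given by the residue field.

\emph{The annulus.} Take a system of two arcs $a,a'$ that cross the annulus. There are two chords, both from $a$ to $a'$. Let $\bH$ be generated by $H_k$ and an invertible element $\pi$ that shifts all indices cyclically. This is the trigonometric Cherednik algebra with zero shift parameter, a flat deformation of $\C[X^{\pm1},w]^{\otimes k}\rtimes S_k$. It is finite over its center $Z$, which is a flat deformation of the ring of invariants \cite{Oblomkov}. By \eqref{eq:demazure}, its localization is that of the affine nil-Hecke algebra. The latter is the algebra of $k!\times k!$ matrices over the $GL_k$-equivariant homology of the affine Grassmannian; see \cite{BFM}. Over the origin of $R_k$, with $\hbar=1$, the fiber of $\bH$ is therefore
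\[
\Mat_{k!}(\cO),\qquad\cO=H_*(\Omega U(k);\C)=\C[u_0^{\pm1},u_1,\dots,u_{k-1}].
\]

Define a $B_k$-module $U$ with value $\bH$ at every occupancy, on which one chord acts by $1$ and the other by the cyclic shift. It has a commuting action of $\bH$, and it lifts the product of $k$ copies of the core. Put
\[
\bU=U\otimes_{R_k}K,\qquad\bA=P_{a^k}\otimes_{R_k}K .
\]
The element $1\in\bH$ gives a map $u:\bA\to\bU$.

\emph{The strip $S(2)$.} Here we use one particle, so $B=A[\hbar]$. The matching arc is the simple module $U$ at $e_1$. Put $c=\Cone(e_0\to e_1)$ and $\ell=\Cone(e_0\to e_2)$. These are modules of lengths 2 and 3, killed by $w$ and $w^2$ respectively, and there is an exact sequence
\begin{equation}\label{eq:cup}
0\to c\to\ell\to c\to U\to0 .
\end{equation}
All its terms are killed by $W=w^{k+1}$. Let $u:\bA\to\bU$ be the map in $\cC(S(2))$ given by $c\to U$.

Call an object of either category a \emph{boundary object} if it has the form $\Ind(X\boxtimes b/w)$. Here we cut along a stop arc $b$, the module $b/w$ has one particle on the small disc so obtained, and $X$ is a perfect $W$-module for the other particles.

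\begin{lemma}\label{lem:cells}
Modulo the localizing subcategory generated by boundary objects, the cone of $u$ is zero for the annulus and is $\bA[2]$ for the strip. The space $\Hom^*(\bA,\bU)$ is even. The algebra $\End^*(\bU)$ is $\Mat_{k!}(\cO)$ for the annulus and $\C[\xi]/\xi^2$ for the strip. The kernel of composition with $u$ is $0$ and $(\xi)$ respectively.
\end{lemma}

\begin{proof}
For the annulus, the chords and permutations generate an undeformed subalgebra $C$. It is the wreath product of the Kronecker algebra, and $B$ is free over it. Identify the derived category of the Kronecker algebra with that of $\mathbb P^1$. The arc $a$ is the structure sheaf, the stop arcs are the points $0$ and $\infty$, and the core is the union of the sheaves $\cO_{\mathbb P^1}(j\cdot0+j\cdot\infty)$. The module $U$ is induced from the corresponding product over $C$.

So $U/P_{a^k}$ is a union of perfect modules. Each is built from induced products that have one factor equal to a stop arc $b$ and the others in $\{a,b\}$. By Lemma \ref{lem:lifts}(2), such a product is representable for the system $\{a,b\}$, so it has the form $\Ind(P_\m\boxtimes b)$. Now $K$ is a summand of the residue field $\C$, and $(R_{k-1}\otimes R_1)\otimes_{R_k}\C$ has finite length. Hence $\Ind(P_\m\boxtimes b)\otimes_{R_k}K$ lies in the thick subcategory generated by boundary objects.

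For the strip, the cone of $e_0/w\to e_2/w$ is the tensor product of $\ell$ with the factorization $(w,w^k)$. As $w^k\ell=0$, this is the cone of $w:\ell\to\ell$. Since $w^2\ell=0$, it generates a thick subcategory that contains $\ell$. Now use \eqref{eq:cup}.

Boundary objects have no maps to $\bU$, by Lemma \ref{lem:lifts}(1) and (M2). For the annulus this gives $\End^*(\bU)=\Hom^*(\bA,\bU)$, which is the fiber of $\bH$ because $\bH$ is flat over $R_k$. For the strip, $\Ext^*(c,U)=\C$ and $\Ext^*(U,U)=\C\oplus\C\xi$ are even, so they survive in $\cC$. With one particle the weight grading persists, and it excludes a correction to $\xi^2=0$.
\end{proof}

\subsection{Multicurves}

Let $\gamma$ be a multicurve with $g$ closed curves and $n$ matching arcs, and put $d=kg+n$. Cut $S$ into pieces, and put no particles on those that miss $\gamma$.

\begin{definition}
The \emph{brane} $\bU_\gamma\in\cC(S)$ is induced from the external product of the objects $\bU$ of the elementary pieces.
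\end{definition}

Equivalently, $\bU_\gamma=U_\gamma\otimes_{R_k^{\otimes g}}K^{\boxtimes g}$, where $U_\gamma$ is induced from the modules $U$. The module $U_\gamma$ lifts the product of the components of $\gamma$, with each closed curve taken $k$ times.

\begin{lemma}\label{lem:brane}
\begin{enumerate}
\item Up to shift, $\bU_\gamma$ does not depend on the cuts or the systems.
\item For each of the cuts, the unit $\bU_\gamma\to\Res\Ind\bU_\gamma$ is an isomorphism in $\cC(S^{\mathrm{cut}})$.
\item $\End^*(\bU_\gamma)=\Mat_{k!}(\cO)^{\otimes g}\otimes(\C[\xi]/\xi^2)^{\otimes n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The components of $\gamma$ are mutually orthogonal, and the closed ones are independent in homology. So the class zero self-extensions of their product lie in even nonnegative degrees. By Lemma \ref{lem:lifts}(2), $U_\gamma$ is the only lift. Its class zero derived endomorphisms have no negative cohomology, and their $H^0$ is the class zero part of $\bH^{\otimes g}$. By truncation, this $R_d[\hbar]$-algebra acts canonically on $U_\gamma$.

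After we invert all nonzero polynomials in $\hbar$ and the dots, $\bH$ becomes the crossed product of $\C(\hbar,x)$ with $\Z^k\rtimes S_k$, with $\Z^k$ acting trivially. So the central elements that are integral over $R_d[\hbar]$ form exactly the subalgebra $R_k^{\otimes g}[\hbar]$. Its automorphisms over $R_d[\hbar]$ are the permutations of the factors, and these are detected modulo $\hbar$. Hence the action of $R_k^{\otimes g}$ is intrinsic too, which proves (1).

Modulo $\hbar$, the unit in (2) is an isomorphism because $\gamma$ misses the cut. Lemma \ref{lem:lifts}(1) and (M2) then give (2). By adjunction, (3) can be computed on the elementary pieces. There it follows from Lemma \ref{lem:cells}, which lets us replace each annular factor of the source by the compact object $\bA$.
\end{proof}

\subsection{Slides}

\begin{theorem}\label{thm:slide}
Let $\gamma$ be one of the multicurves of a Heegaard diagram. If $\gamma'$ is obtained from $\gamma$ by a slide, then $\bU_\gamma\cong\bU_{\gamma'}$ up to shift.
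\end{theorem}

\begin{proof}
Let $\delta$ slide over $\eta$ to become $\delta'$. By Lemmas \ref{lem:cuts} and \ref{lem:brane}, we may work in a regular neighborhood $S$ of $\delta$, $\eta$ and the band, with $\gamma=\delta\cup\eta$. We choose its stops so that a cut along an arc $b$ divides $S$ into the elementary piece $S_\delta$ of $\delta$ and one of the following surfaces $S'$.
\begin{itemize}
\item If $\eta$ is a matching arc, $S'$ is a strip $S(2)$, with arcs $f_0=b$, $f_1$, $f_2$.
\item If $\eta$ is closed, $S'$ is an annulus with core $\eta$. It has stop arcs $b,b'$ on one boundary circle and $b''$ on the other.
\end{itemize}
If $\delta$ is a matching arc, we take $b$ to be the arc $e_2$ of $S_\delta$. The stop arcs of the two pieces, other than $b$, are stop arcs of $S$. Put $\bA_\gamma=\Ind(\bA\boxtimes\bU_\eta)$, and let $u:\bA_\gamma\to\bU_\gamma$ be the induced map.

\emph{Step 1: $\bA_\gamma\cong\bA_{\gamma'}$.}
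There is a diffeomorphism of $S$ that permutes the stops, takes $\delta$ to $\delta'$, and preserves $\eta$ and the object $a$ or $c$ that defines $\bA$. If $\delta$ is closed, it is the half turn that reverses $a$ and exchanges the two boundary circles joined by $a$. If $\delta$ is a matching arc, it pushes the marked point between $e_1$ and $e_2$ around $\eta$. We use this diffeomorphism to transport the decomposition and to define $u':\bA_{\gamma'}\to\bU_{\gamma'}$.

In $S$ we have $\End^*(a)=\C[w]$ or $\End^*(c)=\C$, and this object is orthogonal to $\eta$. So the proof of Lemma \ref{lem:brane}(1) applies to the product of $\eta$ with $a$ or $c$, with the same multiplicities as before. After a shift, we may identify $\bA_\gamma$ with $\bA_{\gamma'}$.

\emph{Step 2: if $Q\in\cC(S_\delta)$ is a boundary object, then $\Hom^*(\Ind(Q\boxtimes\bU_\eta),\bU_{\gamma'})=0$.}
Call a product of arcs \emph{negligible} if it contains a stop arc of $S$, or if all of its arcs miss $\eta$. Such a product is orthogonal to the reduction of $U_{\gamma'}$. By Lemma \ref{lem:lifts}(1) and (M2), a perfect $W$-module has no maps to $\bU_{\gamma'}$ if its underlying module lies in the thick subcategory generated by lifts of negligible products. This settles the case in which the stop arc of $Q$ is not $b$.

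If $Q=\Ind(X\boxtimes b/w)$, we regard the particle on $b$ as belonging to $S'$. Then $\Ind(Q\boxtimes\bU_\eta)=\Ind(X\boxtimes Y)$, where $Y\in\cC(S')$ has one more particle than $\bU_\eta$. We prove the vanishing for every such $Y$. By (M2) we may assume that $Y$ is a finitely generated $\sB/W$-module.

Suppose that $\eta$ is closed, so that $Y$ has $k+1$ particles. Use the system $\{b',b'',f\}$ on $S'$, where $f$ crosses the annulus. The normalized bar resolution of $Y$ relative to $\prod H_\m$ is finite in each class, since its $j$-th term contains at least $j$ chords. So $Y$ lies in the localizing subcategory generated by objects $M\otimes_{H_\m}P_\m$, with $M$ a finitely generated module over the localization of $H_\m/W$. If $\m$ involves $b'$ or $b''$, we are in the negligible case. Otherwise $\m=f^{k+1}$. In $R_{k+1}$ the function $W$ has linear term $\pm(k+1)\varepsilon_{k+1}$, so the object is zero by \eqref{eq:demazure} and (M3).

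Suppose that $\eta$ is a matching arc, so that $Y$ has two particles. By (B5) with $\hbar=1$, the identity of $f_0f_1$ factors through $f_0^2\oplus f_1^2$. On $f_1^2$ the dot $x_2=\bar\rho\rho$ factors through $f_1f_2$. This dot generates the unit ideal of the localized $H_2$, being nonzero in its residual matrix algebra. So the perfect $\sB$-modules are generated by $f_0^2$ and the occupancies that involve $f_2$. After induction with arcs of $S_\delta$, all of these are negligible.

\emph{Step 3.}
By Lemmas \ref{lem:cells} and \ref{lem:brane}(2), the space $\Hom^*(\bA_{\gamma'},\bU_{\gamma'})$ is even. By Lemma \ref{lem:cells} and Step 2, so is $\Hom^*(\Cone(u),\bU_{\gamma'})$. Hence there is a map $\phi:\bU_\gamma\to\bU_{\gamma'}$ with $\phi u=u'$. Step 2 used only that $\gamma'$ contains $\eta$ and misses the stop arcs. So the argument also works in the other direction, and gives $\psi$ with $\psi u'=u$. Then $(\psi\phi-1)u=0$, so $\psi\phi-1$ is nilpotent by Lemmas \ref{lem:cells} and \ref{lem:brane}. The same holds for $\phi\psi-1$, and $\phi$ is an isomorphism.
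\end{proof}

\section{The link homology}\label{sec:invariant}

\subsection{Definition}

The opposite of $B_d(S)$ is the algebra of the oppositely oriented surface. So everything above also applies to left modules, with $-W$ in place of $W$. We write $\bU^{\mathrm{op}}_\gamma$ for the resulting brane.

For a Heegaard diagram $(\Sigma,\alpha,\beta)$ of genus $g$, the derived tensor product $\bU_\beta\otimes_\sB\bU_\alpha^{\mathrm{op}}$ is a $\Z/2$-graded complex, since the potentials cancel. Let $H(\alpha,\beta)$ be its homology. It is a module over $\Mat_{k!}(\cO)^{\otimes2g}$. By construction each brane is finitely generated over the localization of $Z^{\otimes g}$ at the chain level, and $\sB$ has finite global dimension. So $H(\alpha,\beta)$ is finitely generated.

\begin{definition}\label{def:K}
Let $\mathbb F$ be the fraction field of $\cO^{\otimes2g}$, and let $\mathbf e$ be a rank one idempotent of the matrix algebra. We define
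\[
\cK_k(Y,L)=\mathbb F\otimes_{\cO^{\otimes2g}}\mathbf e\,H(\alpha,\beta).
\]
\end{definition}

\begin{lemma}\label{lem:rank}
The dimension of this space depends only on the isomorphism classes of the two branes, up to shift.
\end{lemma}

\begin{proof}
The tensor product $E$ of the endomorphism algebras of the branes acts on $H(\alpha,\beta)$. By Lemma \ref{lem:brane}(3), $E$ has a largest nilpotent ideal $N$, and $\Mat_{k!}(\cO)^{\otimes2g}$ maps isomorphically onto $E/N$. The dimension is the sum of the generic lengths of the $E/N$-modules $N^jH/N^{j+1}H$. This number is intrinsic.
\end{proof}

\subsection{Connected sums and lens spaces}

\begin{lemma}\label{lem:sum}
The dimension is multiplicative under boundary connected sum of diagrams along a pair of stops.
\end{lemma}

\begin{proof}
Both branes of the sum are induced from external products. By adjunction and Lemma \ref{lem:brane}(2), their pairing is the tensor product of the two pairings, compatibly with the actions of $\cO$.
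\end{proof}

\begin{lemma}\label{lem:lens}
For a genus one diagram with no marked points, in which $\alpha$ and $\beta$ meet in $p$ points of the same sign, the dimension is $p^k$.
\end{lemma}

\begin{proof}
Let $M$ be the cohomology of $U_\beta\otimes_BU^{\mathrm{op}}_\alpha$. It is bounded, because $\alpha$ and $\beta$ are independent in homology. The pairing of the reductions is a sum of $k!\,p^k$ copies of $\C[X^{\pm1},Y^{\pm1},w]^{\otimes k}$, all of the same parity. So $M$ is free over $R_k[\hbar]$, and this sum is $M/\hbar$.

The ring $Z\otimes_{R_k[\hbar]}Z$ is flat over $R_k[\hbar]$, and both it and its reduction are domains. The module $M$ is finite over it. Its rank is that of $M/\hbar$, namely $k!^2p^k$. Now set $\hbar=1$. At the generic point of the fiber $\cO\otimes\cO$ over the origin, the maximal ideal is generated by $\varepsilon_1,\dots,\varepsilon_k$. Since $M$ is flat over $R_k$, it is free at that point. The two copies of $K$ pair to $\End^*(K)=\C$, so $H(\alpha,\beta)=M/(\varepsilon_1,\dots,\varepsilon_k)$. This has rank $k!^2p^k$ over $\cO\otimes\cO$, and $\mathbf e$ divides the rank by $k!^2$.
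\end{proof}

\subsection{Perturbation}

A \emph{perturbation} adds a cancelling pair of bridges to the link. We describe it next to a stop. Suppose that $\Sigma=\Sigma_0\cup S_1$, where $S_1$ is a strip $S(2)$ with arcs $f_0,f_1,f_2$, the arc $f_2$ is a stop arc of $\Sigma$, and $\alpha\cap S_1$ is the matching arc. Attach a second strip $S_2$ with arcs $f_2,f_3,f_4$, and number the four marked points in order. Add the matching arc $\mu$ of $S_2$ to $\beta$. In $\alpha$, replace the matching arc of $S_1$ by nested arcs that join 2 to 3 and 1 to 4.

\begin{lemma}\label{lem:perturb}
Perturbation does not change the module $H(\alpha,\beta)$, up to shift.
\end{lemma}

\begin{proof}
For a left module $N$, let $\kappa N$ be obtained by restricting along the cut $f_2$ and pairing with $U_\mu$ over $S_2$. By adjunction, it suffices to show that $\kappa$ takes the new $\alpha$-brane to the old one. Let $M$ be the left module of the nested arcs on $S_1\cup S_2$, and let $U_0$ be that of $\alpha\cap\Sigma_0$. The natural map
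\[
\Ind(U_0\boxtimes\kappa M)\longrightarrow\kappa\Ind(U_0\boxtimes M)
\]
is an isomorphism modulo $\hbar$, because all the curves miss $f_0$. So it is an isomorphism, and we need only identify $\kappa M$ for $\hbar=1$.

The module $U_\mu$ has the resolution $f_3\to f_2\oplus f_4\to f_3$. Hence $\kappa M(f)$ is the total complex of
\[
M(ff_3)\longrightarrow M(ff_2)\oplus M(ff_4)\longrightarrow M(ff_3).
\]
The inner arc meets only $f_2$, and the outer arc meets each of $f_1,f_2,f_3$ once. So $M(f_1f_2)$, $M(f_2^2)$ and $M(f_2f_3)$ have dimensions $1$, $2$ and $1$, each in a single degree, and all other values vanish. Thus $\kappa M(f_0)=0$, and $\kappa M(f_1)$ is one-dimensional.

For $f=f_2$ the two maps are $\bar\rho$ and $\rho$. Since $M(f_3^2)=0$, relation (B5) gives $\rho s\bar\rho=1$ on $M(f_2f_3)$. So $\bar\rho$ is injective, $\rho$ is surjective, and $\kappa M(f_2)=0$. Therefore $\kappa M$ is the simple module at $f_1$, which is the module of the old matching arc.
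\end{proof}

\subsection{Invariance}

\begin{proof}[Proof of Theorem \ref{thm:invariance} and Theorem \ref{thm:properties}(2), (3)]
We use two standard results on closed Heegaard surfaces. Any two choices of meridian and bridge discs for a trivial tangle in a handlebody are related by isotopies and slides (see \cite{Meier}). Any two bridge splittings of $(Y,L)$ become isotopic after stabilizations and perturbations (see \cite{Zupan}).

The complement of $\alpha$ is planar. So an isotopy of a component of $\alpha$ across the deleted disc can be replaced by slides over all the other components, and the same holds for $\beta$. By Theorems \ref{thm:rigid} and \ref{thm:slide} and Lemma \ref{lem:rank}, the dimension depends only on the bridge splitting, and the deleted disc may be placed anywhere. Place it next to the site of a stabilization or perturbation. A stabilization is then a connected sum with the diagram of Lemma \ref{lem:lens} for $p=1$, and a perturbation is as in Lemma \ref{lem:perturb}. This proves invariance. The remaining statements are Lemmas \ref{lem:sum} and \ref{lem:lens}.
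\end{proof}

\section{The three-sphere}\label{sec:sphere}

\subsection{Webster's algebra}

Take $S=S(2n)$ and $d=n$. The representation used in Lemma \ref{lem:pbw} makes $\sB$ act faithfully on polynomials, with $\rho$ acting by 1 and $\bar\rho$ by a dot. By \eqref{eq:demazure}, its image is the localization of Webster's algebra for $\mathfrak{sl}_2$ with $2n$ red strands of weight one and $n$ black strands. The quotient by the occupancies with $m_0>0$ is the tensor product algebra $T$. Here $m_i$ is the number of particles on $e_i$.

This quotient is also the derived quotient. Indeed, $Ae_0\otimes_{\C[w]}e_0A\to A$ is injective, so the derived quotient of $A$ by $e_0$ is concentrated in degree zero. The same then holds for the wreath product, and for its graded deformation. Thus $\Ext$ and $\operatorname{Tor}$ between $T$-modules are the same over $T$ and over $\sB$.

For $0<i<2n$, let $\cS_i$ be the category of $T$-modules that vanish on all occupancies with $m_i=0$. We need the following results.

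\begin{theorem}[Webster \cite{Webster,Webster-2}; see also \cite{BFK}]\label{thm:webster}
\begin{enumerate}
\item The algebra $T$ is finite-dimensional and has finite global dimension. The action of $R_n$ factors through $H^*(\mathrm{Gr}(n,2n))$.
\item The projectives $P_\m$ with $m_0=0$ and all $m_j\leq1$ form a basis of the Grothendieck group. Those with $m_i=0$ span the rational Grothendieck group of their endomorphism algebra, which is again a tensor product algebra.
\item The $i$-th cup functor $C_i$ is an equivalence onto $\cS_i$. Let $C_i^L$ be its derived left adjoint. The crossing functor $G_i$, the fiber of $1\to C_iC_i^L$, is an autoequivalence of $D^b(T)$. It fixes the $P_\m$ with $m_i=0$ and shifts the objects of $\cS_i$ by $[1]$.
\item Cups, caps and crossings define tangle invariants up to shift. The invariant of a link is its Khovanov homology.
\end{enumerate}
\end{theorem}

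\begin{lemma}\label{lem:dictionary}
Let $\gamma$ consist of $n$ matching arcs in $S(2n)$. For $\hbar=1$, the module $U_\gamma$ is, up to shift, the object of $D^b(T)$ assigned to the corresponding trivial tangle.
\end{lemma}

\begin{proof}
For $n$ adjacent cups, both objects are the one-dimensional module at $e_1e_3\cdots e_{2n-1}$. Every $\gamma$ is obtained from this one by a braid. So we compare $G_i$ with the equivalence $F_i$ that Theorem \ref{thm:rigid} attaches to the $i$-th half twist.

The half twist, in the appropriate direction, fixes $e_j$ for $j\neq i$ and takes $e_i$ to $\Cone(e_i\to e_{i-1}\oplus e_{i+1})$. By uniqueness of lifts, $F_i$ fixes $P_\m$ if $m_i=0$. If $m_i=1$, induction from the cuts $e_{i\pm1}$ shows that $F_iP_\m=\Cone(P_\m\to P')$, where $P'$ is a sum of two representables with $m_i=0$. If $m_i\geq2$, then $P_\m$ is a summand of a sum of representables with $m_i=1$ and the same $m_0$. This follows from the last dot on $e_i$, as in Step 2 of Theorem \ref{thm:slide}. Hence $F_i$ preserves the subcategory generated by the occupancies with $m_0>0$, and so it acts on $D^b(T)$.

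Let $V\in\cS_i$ be simple. These formulas show that $F_i^{-1}V[1]$ is a module, with values of the same dimension as those of $V$ whenever $m_i\leq1$. By Theorem \ref{thm:webster}(2) it is $V$. So $F_iV\cong V[1]$.

Now let $\Phi$ be any autoequivalence of $D^b(T)$ that fixes the $P_\m$ with $m_i=0$ and the simple objects of $\cS_i$. A complex lies in positive degrees exactly when it receives no maps from nonnegative shifts of these objects, as one sees from its lowest cohomology. So $\Phi$ preserves the standard t-structure. By Theorem \ref{thm:webster}(2), it fixes every simple module.

Let $\mathcal G$ be the group of autoequivalences that fix every simple module. Apply the last paragraph to $G_i^{-1}F_i$, and to $G_i^{\pm1}\Phi G_i^{\mp1}$ for $\Phi\in\mathcal G$. We find that $F_i\in G_i\mathcal G$ and that $G_i$ normalizes $\mathcal G$. So a word in the $F_i^{\pm1}$ and the same word in the $G_i^{\pm1}$ agree on every simple module.
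\end{proof}

\subsection{Khovanov homology and the skein triangle}

\begin{proof}[Proof of Theorem \ref{thm:kh}]
By Theorem \ref{thm:invariance} we may use a genus zero diagram with $n$ bridges. Then $\Sigma=S(2n)$ and $\mathbb F=\C$. The power sum $W$ is an alternating sum of Schur polynomials of hooks of size $k+1$. No such hook fits in an $n\times n$ box, so $W=0$ in $T$.

Every complex of $T$-modules is thus a $W$-module with zero homotopy. Since $U_\alpha$ and $U_\beta$ have no negative self-extensions, their $W$-module structures are unique, and so they are of this form. Consider the natural map from their derived tensor product over $\sB$ to that over $T$. It is a quasi-isomorphism of bounded complexes and commutes with the homotopies, which vanish on the target. Hence
\[
\cK_k(S^3,L)=H^*\big(U_\beta\otimes^L_TU_\alpha^{\mathrm{op}}\big).
\]
Take $\alpha$ to consist of adjacent caps. By Lemma \ref{lem:dictionary} and Theorem \ref{thm:webster}(4), the right side is the Khovanov homology of $L$ or of its mirror image, according to convention. These have the same dimension.
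\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:properties}(1)]
Choose a Heegaard splitting in which the ball containing the crossing lies in the $\beta$-handlebody, with its two strands as bridges. The three diagrams then have the same $\alpha$. Their multicurves $\beta$ differ only in a disc, which contains two matching arcs and meets no other component. By Lemma \ref{lem:cuts} we can split off this disc as a strip $S(4)$.

By Lemma \ref{lem:dictionary} and Theorem \ref{thm:webster}(3), the three modules on the strip form an exact triangle in $D^b(T)$. Since $k\geq4$ we have $W=0$ in $T$, so the three branes form an exact triangle. Take the external product with the remaining components, induce, and pair with $\bU_\alpha^{\mathrm{op}}$. We obtain a long exact sequence of $\Mat_{k!}(\cO)^{\otimes2g}$-modules. It stays exact after we apply $\mathbf e$ and tensor with $\mathbb F$.
\end{proof}

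\begin{example}
Suppose that a link $L$ of bridge number at most $k/2$ lies in a ball in the lens space $L(p,q)$. Then $\dim\cK_k(L(p,q),L)=p^k\dim\Kh(L;\C)$.
\end{example}

\section{Possible further directions}\label{sec:directions}

Nothing in this section is proved. Manolescu \cite{Manolescu} identified the Seidel--Smith space with an open subset of the Hilbert scheme of a conic bundle over the plane. We expect $\sB$ to describe the Fukaya category of the analogous space for a conic bundle over $\Sigma$, with $W$ coming from a partial compactification by an orbifold divisor. The brane of a handlebody would then be a product of $n$ spheres and $kg$ tori. This suggests that the Seidel--Smith space should be generalized, in positive genus, by a sequence of spaces of complex dimension $2(kg+n)$.

It would also be useful to construct maps for four-dimensional cobordisms, to recover some of the bigrading outside $S^3$, and to decide whether $\cK_k$ detects the unknot in rational homology spheres.

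\appendix

\section{Fukaya categories of surfaces}\label{app:fukaya}

The morphisms of $\cD(S)$ are generated by intersection points and by boundary paths that avoid the stops, and the operations count immersed polygons; see \cite{HKK}. The powers of $w$ are additive under gluing of polygons. So the $A_\infty$ relations, and invariance under isotopy in $S\setminus P$, hold as usual. Modulo $w$ we obtain the category of the same arcs in the punctured surface $S\setminus P$.

\begin{proof}[Proof of Lemma \ref{lem:fukaya}]
The morphisms between arcs of $\Gamma$ have the finitely many boundary paths as a $\C[w]$-basis. The bigons give the products $w$, and higher products vanish because the class determines the degree. The algebra $A/w$ is gentle. Every arc of $S\setminus P$ with ends on $\partial S$ is a finite string complex of projective $A/w$-modules \cite{OPS}. So $\Gamma$ generates modulo $w$, and it generates $\cD(S)$ by the graded Nakayama lemma.

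Each of the at most two chords that end on an arc $e$ generates a submodule of the projective at $e$. This submodule is projective if the chord lies in a bigon. Otherwise it has a finite resolution by the preceding sides of the face. The intersection of the two submodules is zero, projective, or isomorphic to one of them. The quotient by their sum is $\C$ or $\C[w]$. So every graded simple module has finite projective dimension.

The statements about closed curves follow from the description of morphisms by intersection points. A matching arc in a strip $e_0,e_1,e_2$ of a system is the complex $e_1\to e_0\oplus e_2\to e_1$, on which $w$ is null-homotopic. Modulo $w$ this is the band complex of a figure eight around the two marked points. This gives the orthogonality statements and the value on an arc that crosses once, and the endomorphisms follow. If $U'$ is defined by another strip, the generator of $U'(e_1)$ extends to a map from the complex to $U'$. This map is an isomorphism on $e_1$, and both modules vanish on the other arcs of the system. So the module does not depend on the strip.
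\end{proof}

\section{Matrix factorizations}\label{app:mf}

The algebra $\sB$ is finite and free over a regular local ring $R$, has finite global dimension, and lies in degree zero after regrading by the class. The category $\cC$ is the homotopy category of projective $\sB$-modules, graded by class and by $\Z/2$, with an odd operator whose square is $W$. Infinite rank is allowed, and $\Hom^*$ is summed over classes.

A \emph{$W$-module} is a dg $\sB$-module with an operator $\epsilon$ of degree $-1$ such that $\epsilon^2=0$ and $d\epsilon+\epsilon d=W$. It is \emph{perfect} if it is perfect over $\sB$, and \emph{bounded} if it has finitely many degrees in each class. We use the following facts; see \cite{Orlov,Positselski,Preygel}.

\begin{enumerate}
\item[(M1)] A bounded $W$-module defines an object of $\cC$, by taking $d+\epsilon$ on a resolution that is projective over $\sB$. This preserves exact triangles and takes increasing unions to homotopy colimits. It is compatible with external products, and with $R$-linear functors given by bimodules that are perfect on both sides.

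\item[(M2)] The finitely generated $\sB/W$-modules are compact generators of $\cC$. If $X$ is a perfect $W$-module and $N$ is a bounded one, then $\Hom^*_\cC(X,N)$ is obtained from $\Ext^*_{\sB/W}(X,N)$ by inverting the Eisenbud operator. There is a spectral sequence converging to it from $\Ext^*_\sB(X,N)$. In particular it vanishes if $\Ext^*_\sB(X,N)$ does, and quasi-isomorphic bounded $W$-modules are isomorphic in $\cC$.

\item[(M3)] For a matrix algebra over $R$, the category is zero if $R/W$ is regular.
\end{enumerate}

\end{document}
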